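\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\def\k{\varepsilon}
\def\pa{\partial}
\def\X{\mathcal X}
\def\Hs{\mathcal H}
\def\hD{\widehat D}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title{Instability of self-similar naked singularities\\ in the Einstein-Euler system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ori and Piran predicted that a relativistic gas with pressure $p=\k\rho$ can collapse self-similarly to a naked singularity, and Guo, Had\v zi\'c and Jang constructed such solutions for small $\k$. These singularities are a threat to weak cosmic censorship only if they are stable, and the known rigorous instability results use rough perturbations. We prove that for $0<\k\le\frac13$ every naked singularity with a smooth, radially symmetric, self-similar profile is unstable under $C^\infty$ perturbations. For $\frac19\le\k\le\frac13$ the data forming one are meagre already within radial symmetry. For $\k<\frac19$ an arbitrarily small rotation destroys the singularity.

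The proof uses no numerics and no classification of profiles. A monotonicity lemma shows that for $\frac19\le\k\le\frac13$ light can escape only if the gas flows outward somewhere inside the backward sound cone. A self-adjoint form of the linearised equations turns this outflow into a growing mode. Compensated compactness then gives the nonlinear statement.
\end{abstract}

\tableofcontents

\section{Introduction}

A self-gravitating perfect fluid consists of a Lorentzian $4$-manifold $(\mathcal M,g)$, a density $\rho>0$ and a future-directed unit velocity $u$. In units with $4\pi G=1$ they solve the Einstein-Euler system
\begin{equation}\label{EE}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\;g=2\big((\rho+p)\,u^\flat\otimes u^\flat+p\,g\big),\qquad p=\k\rho .
\end{equation}
The constant $\k\in(0,1)$ is the squared sound speed. The range $0<\k\le\frac13$ runs from nearly pressureless matter to radiation.

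The weak cosmic censorship conjecture \cite{Pe,Ch99a} asserts that singularities arising from generic data cannot be seen from far away. For a scalar field in radial symmetry, Christodoulou first constructed self-similar naked singularities \cite{Ch94} and then proved that naked singularities are unstable in a low regularity class \cite{Ch99b}. For \eqref{EE}, the first of these steps was taken numerically by Ori and Piran \cite{OP}, and rigorously for small $\k$ by Guo, Had\v zi\'c and Jang \cite{GHJ}. Their relativistic Larson-Penston (RLP) solution is real-analytic across the past light cone of the singularity. It is not the only candidate. Numerical studies find many more self-similar solutions \cite{OP,CG}, among them the critical solution of Evans and Coleman \cite{EC}.

We take the second step for self-similar singularities, in the smooth class and for all radial profiles at once. The terms in the following theorems are defined in Section~\ref{SS:FORM}.

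\begin{theorem}[Self-similar naked singularities are non-generic]\label{T:MAIN}
Let $\frac19\le\k\le\frac13$. In the Baire space $\X_{\rm rad}$ of smooth, radially symmetric, asymptotically flat data, the data that form a self-similar naked singularity lie in a countable union of nowhere dense sets.
\end{theorem}

For small $\k$ the analogue of Theorem~\ref{T:MAIN} is expected to fail, since the RLP solution appears numerically to be an attractor in radial symmetry \cite{HM}. There we break the symmetry.

\begin{theorem}[Instability under rotation]\label{T:ROT}
Let $0<\k<\frac19$, let $(\bar g,k)\in\X_{\rm rad}$, and let $\Omega\subset\mathbb R^3$ be any closed ball. There is a smooth compactly supported tensor $k_1$ with the following property. For all small $\delta\neq0$ the datum $(\bar g,k+\delta k_1)$ has a neighbourhood, in the space $\X$ of data without symmetry, in which no flow line starting in $\Omega$ ends in an isotropic self-similar singularity.
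\end{theorem}

Together the two theorems show that for $0<\k\le\frac13$ no smooth radial self-similar naked singularity is stable under smooth perturbations. In particular the singularities of \cite{GHJ} are not. Theorem~\ref{T:MAIN} rests on the following linear result.

\begin{theorem}[The growing mode]\label{T:MODE}
Let $\frac19\le\k\le\frac13$. Every naked profile has a radial mode, smooth in the closed backward sound cone, which grows like $L^{-\lambda}$ as the length scale $L$ tends to zero, with
\[
\lambda>\frac{1+3\k}{1+\k}.
\]
\end{theorem}

For radiation this gives $\lambda>\frac32$. The numerical value for the Evans-Coleman solution is $2.81$ \cite{KHA}, and its reciprocal is the critical exponent of black hole formation.

The closest rigorous results are those of Li and Zhu \cite{LZ} and Li, Li and Zhu \cite{LLZ}. They show that trapped surfaces form when the RLP solution is perturbed in $C^{1,\alpha}$, by an external scalar field and by gravitational waves respectively. Remark~1.4 of \cite{LLZ} asks for smooth perturbations leading to instability. Regularity matters in such questions: Christodoulou's examples are stable in a suitable H\"older class \cite{Zh,SZ}. In Newtonian gravity, Guo, Had\v zi\'c, Jang and Schrecker \cite{GHJS} proved that the Larson-Penston solution is radially stable. Without gravity, Cicortas, Rodnianski and Sandine \cite{CRS} study the instability of self-similar implosions and propose a counterpart of cosmic censorship.

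Several ideas below have antecedents. The growing rotational mode for $\k<\frac19$ is due to Gundlach \cite{Gu}. Theorem~\ref{T:ROT} is a nonlinear version of his observation, and is the easy part of this paper. Mitsuda and Tomimatsu \cite{MT} reduced radial perturbations to one wave equation. Detecting growing modes from the zeros of a symmetry mode is classical Sturm theory, used for wave maps by Bizo\'n \cite{Bi}. Section~\ref{S:NONLIN} is close in spirit to the perturbation theory of Keller and Liverani \cite{KL}.

We do not prove the full censorship conjecture for \eqref{EE}. We say nothing about shocks, about singularities that are not self-similar, or about the final state of the perturbed solutions. For $\k<\frac19$ we obtain open sets of good data accumulating at every radial datum, and not a residual set. For $\frac13<\k<1$, Theorems~\ref{T:MAIN} and~\ref{T:MODE} hold with the same proofs for profiles with outflow somewhere inside the sound cone, but we have not shown that every naked profile has it.

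\section{Methodology and outline}

Throughout we write
\[
K=1+\k,\qquad \kappa=\sqrt\k,\qquad \lambda_g=\frac{1-\k}{K},\qquad \mu=\frac{1+3\k}{3K},\qquad n=\rho^{1/K}.
\]

\subsection{Formulation of the problem}\label{SS:FORM}

\subsubsection{Initial data}
The constraint equations express the energy density $\mathsf E$ and the momentum density $\mathsf J$ on a slice through its metric $\bar g$ and second fundamental form $k$. If $\mathsf v$ is the fluid velocity relative to the slice, then
\[
\mathsf E=\rho\,\frac{1+\k|\mathsf v|^2}{1-|\mathsf v|^2},\qquad \mathsf J=\frac{K\rho\,\mathsf v}{1-|\mathsf v|^2}.
\]
This is a diffeomorphism from $\{\rho>0,\ |\mathsf v|<1\}$ onto $\{\mathsf E>|\mathsf J|\}$. So a datum for \eqref{EE} is just a pair $(\bar g,k)$ with $\mathsf E>|\mathsf J|$. We let $\X$ be the set of smooth such pairs on $\mathbb R^3$, topologised by the seminorms
\[
\sup\ \langle x\rangle^{1+i}|\pa^i(\bar g-g_{\rm Eucl})|+\sup\ \langle x\rangle^{2+i}|\pa^ik|<\infty,\qquad i\ge0 .
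\]
We let $\X_{\rm rad}$ be the radially symmetric data. Both are $G_\delta$ subsets of Fr\'echet spaces, hence Baire spaces. The decay rates play no role, because all our perturbations have compact support. We use freely the existence of maximal globally hyperbolic developments and Cauchy stability on compact sets \cite{CB,FR}.

\subsubsection{Comoving coordinates}
For a radial solution the form $n^\k u^\flat$ is closed, and we write it as $-d\tau$. Let $4\pi N$ be the particle number inside a sphere of area radius $r$. Then
\[
g=-n^{-2\k}d\tau^2+(nr^2)^{-2}dN^2+r^2\gamma_{\mathbb S^2},\qquad u=n^\k\pa_\tau,\qquad e=nr^2\pa_N .
\]
Put $\dot f=uf$, $f'=ef$, $U=\dot r$, $\Gamma=r'$ and $P=\rho r^2$, and let $m$ be the Hawking mass. The field equations \cite{MS} are
\begin{gather}
r_\tau=n^{-\k}U,\quad r_N=\frac{\Gamma}{nr^2},\quad m_\tau=-\k Pr_\tau,\quad m_N=Pr_N,\quad \Gamma^2=1+U^2-\frac{2m}r,\label{FIRST}\\
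\frac{\dot n}n=-\frac{U'}\Gamma-\frac{2U}r,\qquad \dot\Gamma=-\k U\frac{n'}n,\qquad \dot U=-\k\Gamma\frac{n'}n-\frac m{r^2}-\k\rho r.\label{EVOL}
\end{gather}
Where $U\Gamma\ne0$, \eqref{EVOL} follows from \eqref{FIRST}. The first two equations come from $r_{\tau N}=r_{N\tau}$ and $m_{\tau N}=m_{N\tau}$, and the third from the $\tau$-derivative of the formula for $\Gamma^2$. The same holds for the linearised equations.

Given a time $\tau_*$, define the length scale $L$, the similarity variables $(\sigma,y)$ and the rescaled log-density $\ell$ by
\begin{equation}\label{SIM}
\tau_*-\tau=L^{\lambda_g}/\lambda_g,\qquad \sigma=-\log L,\qquad y=(3N)^{1/3}L^{-\mu},\qquad \ell=\log(L^{2/K}n).
\end{equation}

\subsubsection{Profiles and singularities}

\begin{definition}[Naked profile]\label{D:PROFILE}
A \emph{profile} is a smooth radial solution with a regular centre and a complete, rotation-invariant vector field $X$ which satisfies $\mathcal L_Xg=2g$ and is past-directed timelike at the centre. It is \emph{naked} if there is an outgoing radial null geodesic from the centre along which $r\to\infty$ and $X$ does not remain timelike.
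\end{definition}

We call this geodesic \emph{the ray}. By scaling, light then escapes from points arbitrarily close to the singularity. The condition on $X$ says that the singularity has a past light cone. The RLP solution is a naked profile \cite{GHJ}. The \emph{sonic point} is the first point of the ray at which the fluid moves with speed $\kappa$ relative to $X$. The \emph{subsonic region} is swept out by the scalings of the part of the ray before it. For the right choice of $\tau_*$, a profile gives functions $(\bar\ell,\bar U)$ of $y$ alone, and we write $y_*$ for the value of $y$ at the sonic point.

\begin{definition}[Formation, radial case]\label{D:FORM}
A radial datum \emph{forms a self-similar naked singularity} if there are a naked profile, a number $y_2>y_*$ and times $\tau_0<\tau_*$ such that its development contains the region $\{\tau_0\le\tau<\tau_*,\ y\le y_2\}$, and $(\ell,U)\to(\bar\ell,\bar U)$ in $C^1[0,y_2]$ as $\sigma\to\infty$.
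\end{definition}

No rate of convergence is assumed. At the centre of any profile, $\rho$ is proportional to $(T-t)^{-2}$ in proper time $t$, and the flow is isotropic. So the next definition covers every singularity whose rescalings about a flow line converge in $C^1$ to a radial profile.

\begin{definition}[Formation, no symmetry]\label{D:ISO}
A flow line with proper time $t\in[0,T)$ \emph{ends in an isotropic self-similar singularity} if $(T-t)\nabla u\to-\frac2{3K}\,\mathrm{Id}$ on $u^\perp$ as $t\to T$.
\end{definition}

\subsection{Escape of light forces outflow (Sections~\ref{S:ODE}--\ref{S:OUT})}
Suppose that $\frac19\le\k\le\frac13$ and that the gas falls inward throughout the subsonic region. A barrier argument shows that the infall speed at the sonic point is at least $\frac37$. This makes the focusing parameter $\mathcal R=KP/(\Gamma+U)^2$ of outgoing light larger than $1$ there. Beyond the sonic point $\mathcal R$ increases, and $\mathcal R>1$ keeps the ray from approaching a Cauchy horizon. So in a naked profile $U$ changes sign inside the sound cone.

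\subsection{The growing mode (Section~\ref{S:MODE})}
We find a combination of the radial displacement and the mass perturbation that solves a regular Sturm-Liouville equation. The velocity of the profile solves this equation at an explicit energy. Its zero forces an eigenvalue below that energy.

\subsection{The nonlinear problem (Sections~\ref{S:NONLIN}--\ref{S:ROT})}
We compare two solutions that both stay near a profile. The high-frequency part of their difference grows essentially no faster than $L^{-1}$, which is slower than the mode. This gives an invariant expanding cone in $L^2$, and the difference can never enter it. Solving backward in time, we place a small smooth perturbation of any exceptional solution in this cone. Section~\ref{S:ROT} treats rotation by the transport of vorticity.

\section{The self-similar system in comoving coordinates}\label{S:ODE}

Fix a naked profile. Then $Xr=r$, $Xm=m$, $X\rho=-2\rho$ and $XN=3\mu N$. We normalise $\tau$ so that $X\tau=\lambda_g\tau$, and write
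\[
X=r(-\alpha u+\beta e),\qquad\text{so that}\qquad \beta\Gamma-\alpha U=1,\quad \alpha rn^\k=-\lambda_g\tau,\quad \beta nr^3=3\mu N .
\]
Along the ray, away from the centre,
\begin{equation}\label{SIGNS}
\beta>0,\qquad \alpha+\beta>0,\qquad \Gamma+U>0 .
\end{equation}
The first bound holds since $N>0$. If the second failed, $X$ would be tangent to the ray at one point. Its flow permutes outgoing null geodesics, so it would be tangent everywhere, which is false at the centre. The third holds since $r$ is an unbounded concave function of the affine parameter, by the Raychaudhuri equation. It follows that $\Gamma>0$ wherever $\alpha>0$ or $U\le0$.

Where $\Gamma>0$ and $\alpha\ne0$ we define
\[
V=\frac\beta\alpha,\quad w=-\frac U\Gamma,\quad h=\frac wV,\quad D=\frac r\Gamma\,e,\quad s=D\log P,\quad \Pi=\frac{K^2P}{\Gamma^2(1+h)} .
\]
Here $V$ is the speed of the fluid relative to $X$, $w<1$ is the infall speed, and $1+h=1/(\beta\Gamma)>0$. The operator $D$ is $d/d\log r$ on the slices $\tau=\rm const$. The sonic point is the first point with $V=\kappa$.

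\begin{lemma}[The ODE system]\label{L:ODE}
We have $m/r=P(1-\k h)/(1+h)$ and
\begin{align}
K\,DU&=-\Gamma V(s-2\k h),\qquad K\,D\log\Gamma=\k h(s-2),\label{DU}\\
\Pi&=\k(2-s)+V^2(s-2\k h),\label{PI}\\
K\,D\log|V|&=A:=(1-\k)(1-s)+(1+3\k)h,\label{DV}\\
K\,Dw&=V\big[s-2\k h+\k h^2(2-s)\big],\qquad K\,Dh=(1+h)\big[(1-\k h)s-Kh\big],\label{DH}\\
K\,D\log\Pi&=B:=\k s(1-h)+(1+5\k)h,\label{DPI}\\
K(\k-V^2)\,Ds&=-(\k-V^2)(2-s)B+2V^2Q,\label{DS}
\end{align}
where
\begin{equation}\label{Q}
Q=(1+5\k)h(s-s_0)-(1-\k)s(s-s_1),\qquad s_0=\frac{1+6\k-3\k^2}{1+5\k},\quad s_1=\frac{1-3\k}{1-\k}.
\end{equation}
\end{lemma}

\begin{proof}
The formula for $m$ is $Xm=m$ combined with \eqref{FIRST}. If $Xf=cf$, then
\begin{equation}\label{DOT}
r\dot f=\Gamma V\big(Df-c(1+h)f\big).
\end{equation}
In particular $K\,D\log n=s-2$ and $Kr\dot n/n=\Gamma V(s+2h)$. The three equations \eqref{EVOL} now become \eqref{DU} and \eqref{PI}. Since $D\tau=0$ and $D\log N=3\mu(1+h)$, the formulas for $\alpha$ and $\beta$ give
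\[
K\,D\log|\alpha|=-(\k s+1-\k),\qquad K\,D\log\beta=(1+3\k)h-s .
\]
This is \eqref{DV}. Equations \eqref{DH} and \eqref{DPI} follow from the definitions. Finally, differentiate \eqref{PI} and substitute $\Pi=(\k-V^2)(2-s)+2V^2(1-\k h)$. We obtain \eqref{DS} with $Q=A(s-2\k h)-\k K\,Dh-(1-\k h)B$, which expands to \eqref{Q}.
\end{proof}

In the closed subsonic region $m>0$ off the centre, so $1-\k h>0$. Also $-1<-V<w<1$. At the centre $s=2$ and $m/(rP)=\frac13$, so $h=2/(1+3\k)$ and $U<0$ nearby. The system \eqref{DV}, \eqref{DH}, \eqref{DS} for $(V,h,s)$ is regular for $0<V<\kappa$ and leaves $\{h=s=0\}$ invariant. Hence $s\ne0$ at every zero of $h$ in the open subsonic region, and by \eqref{DH} \emph{these zeros are simple}.

\section{The sonic point analysis}\label{S:SONIC}

By \eqref{DS} and smoothness, $Q=0$ at the sonic point. Let $\xi\le0$ denote $\log r$, shifted to vanish there.

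\begin{lemma}[Transversality]\label{L:TRANS}
For every $0<\k<1$ we have $A>0$ at the sonic point.
\end{lemma}

\begin{proof}
Clearly $A\ge0$. Suppose that $A=0$. Then $\k-V^2=O(\xi^2)$, so $Q=O(\xi^2)$ by \eqref{DS}, and $DQ=0$ at the sonic point. Regard $Q$ as a function of $(A,h)$. On the line $A=0$ we have $s=1+\frac{1+3\k}{1-\k}h$ and
\[
Q=q(h):=2\k s(h-1)-(1+6\k-3\k^2)h,\qquad \frac{\pa Q}{\pa A}=\frac{K(1+h)}{1-\k}>0 .
\]
The quadratic $q$ is convex, $q(0)=-2\k$, and
\[
\kappa(1+\kappa)\,q(1/\kappa)=-(1-\kappa)(1+4\kappa^2+4\kappa^3+3\kappa^4)<0 .
\]
Since $h=w/\kappa<1/\kappa$ and $q(h)=0$, we must have $h<0$ and $q'(h)<0$. Then $q(h)=0$ gives $s>0$, and \eqref{DH} gives $Dh>0$. Now $DQ=0$ implies $DA>0$. So $V$ has a strict local minimum at the sonic point, although $V<\kappa$ before it. This is a contradiction.
\end{proof}

\begin{lemma}[Infall is fast]\label{L:FAST}
Let $\frac19\le\k\le\frac13$ and suppose that $U\le0$ in the subsonic region. Then $w\ge\frac37$ at the sonic point.
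\end{lemma}

\begin{proof}
In this range $1\le s_0<2$ and $0\le s_1<1$.

{\em Step 1. $h>0$ up to and including the sonic point.} Interior zeros are simple, so there are none. Suppose that $h=0$ at the sonic point. Then $Dh\le0$ gives $s\le0$, and $Q=0$ gives $s=0$. Thus $s,h=O(|\xi|)$, while $\k-V^2$ is comparable to $|\xi|$ by Lemma~\ref{L:TRANS}. We have $Q=(1-3\k)s+O(s^2+|h|)$ with $1-3\k\ge0$. So \eqref{DS} yields
\[
\operatorname{sign}(s)\,Ds\ge-C\big(|s|+|h|/|\xi|\big).
\]
Let $\bar s(\xi)=\sup_{[\xi,0]}|s|$. By \eqref{DH}, $|h|\le C|\xi|\bar s$. Integrating from $\xi$ to $0$ gives $\bar s\le C|\xi|\bar s$. Hence $s=h=0$ for small $\xi$, which is impossible.

{\em Step 2. $s>s_0$ at the sonic point.} Put $\hat h=Kh/(1-\k h)$. Then $Dh$ has the sign of $s-\hat h$, and $\hat h=2$ at the centre. Substituting $h=s/(K+\k s)$ in \eqref{Q} gives
\begin{equation}\label{QNEG}
Q=-\frac{\k s(2-s)\big(4-(1-\k)s\big)}{K+\k s}<0\qquad\text{if } s=\hat h\in(0,2).
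\end{equation}
For $s\le s_0$ the function $Q$ is nonincreasing in $h$. So $Q<0$ if $0<s\le\min(s_0,\hat h)$. By \eqref{Q}, also $Q<0$ if $s\le0<h$.

Suppose that $s\le s_0$ at the sonic point. Since $Q=0$, we then have $\hat h<s<2$ there. Move towards the centre. As long as $s>\hat h$, the function $\hat h$ decreases in this direction. At a first point with $s=\hat h$ we would have $D\hat h=0$, and $Ds<0$ by \eqref{DS}, \eqref{QNEG} and $B>0$. This is incompatible with $s>\hat h$ on its outer side. So $\hat h$ decreases all the way to the centre, where it equals $2$. This is a contradiction.

{\em Step 3.} Let $t=s-s_0>0$. From $Q=0$ and $s_0\ge1$,
\[
(1+5\k)h\ge(1-\k)\frac{(1+t)(1-s_1+t)}t\ge\big(\sqrt{1-\k}+\sqrt{2\k}\big)^2\ge2 .
\]
The last bound is an equality at $\k=\frac19$. Hence $w=\kappa h\ge2\kappa/(1+5\kappa^2)$, which is at least $\frac37$ for $\frac13\le\kappa\le\frac35$.
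\end{proof}

\section{The monotonicity lemma and outflow}\label{S:OUT}

Beyond the sonic point $\alpha$ may vanish. We therefore use $\theta=1/V=\alpha/\beta$, which exceeds $-1$ by \eqref{SIGNS}, and the derivative $\hD=VD=(r/\Gamma)u$. Note that $h=w\theta$. For scale-invariant $f$, the derivatives along the ray are
\begin{equation}\label{RAY}
(u+e)f=\frac\Gamma r(1+\theta)\hD f,\qquad (u+e)\log r=\frac\Gamma r(1-w).
\end{equation}
We introduce
\[
G=V^2(s-2\k h),\qquad Y=\frac\Pi{1-\k h},\qquad \mathcal R=\frac{KP}{(\Gamma+U)^2}=\frac{\Pi(1+h)}{K(1-w)^2}.
\]
The function $G=-K\hD U/\Gamma$ is smooth across $\theta=0$, and \eqref{PI} reads
\begin{equation}\label{GY}
(1-\k\theta^2)\,G=\Pi-2\k(1-\k h)=(1-\k h)(Y-2\k).
\end{equation}

\begin{lemma}[Monotonicity]\label{L:MONO}
With $\Xi=\big(1+3\k-2\k(1+2\k)h\big)/(1-\k h)$ we have
\begin{align}
K\hD w&=(1-\k h^2)G+2\k w^2(1-\k h),\label{MW}\\
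K\hD\log Y&=2\k\theta G+Kw\,\Xi,\label{MY}\\
K\hD\log\mathcal R&=2\k Kw+\frac{4\k w(1-\k h)}{1-w}+G\Big[K\theta+\frac{2(1-\k w\theta^2)}{1-w}\Big],\label{MR}\\
K\hD\theta&=-(1-\k)-(1+\k+2\k^2)w\theta+(1-\k)\theta^2G.\label{MT}
\end{align}
If $\k\le\frac13$, $0<w<1$, $-1<\theta\le1/\kappa$ and $G\ge0$, then $\Xi>0$, $\hD\mathcal R>0$ and $K\hD w\ge2\k(1-\kappa)w^2$.
\end{lemma}

\begin{proof}
Insert $s=2\k h+\theta^2G$ in Lemma~\ref{L:ODE}. This gives the identities for $\theta\neq0$, and by continuity for all $\theta$. Under the stated assumptions $-1<h<1/\kappa$. So the numerator of $\Xi$ exceeds $1-2\kappa+3\kappa^2-4\kappa^3$, which decreases in $\kappa$ and is positive at $\kappa=1/\sqrt3$. The bracket in \eqref{MR} is at least $2-K>0$.
\end{proof}

\begin{proposition}[Naked profiles have outflow]\label{P:OUT}
Let $\frac19\le\k\le\frac13$. In every naked profile, $U>0$ somewhere in the subsonic region.
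\end{proposition}

\begin{proof}
Suppose not, so that Lemma~\ref{L:FAST} applies.

{\em Step 1. At the sonic point $\mathcal R>1$ and $G>0$.} There $Y=2\k$, so
\[
\mathcal R=\mathcal R_*:=\frac{2\kappa(1-\kappa w)(\kappa+w)}{K(1-w)^2}.
\]
This increases with $w$. At $w=\frac37$ it equals $\kappa(21+40\kappa-21\kappa^2)/(8+8\kappa^2)$. The difference $21\kappa+32\kappa^2-21\kappa^3-8$ of numerator and denominator increases on $[0,1]$ and is positive at $\kappa=\frac13$. So $\mathcal R_*>1$.

Differentiating \eqref{GY} at the sonic point and using \eqref{DV} and \eqref{MY}, we find
\[
(s-2\k h)\big(A-2\k(1-\k h)\big)=K(1-\k h)h\,\Xi>0 .
\]
If $s\le2\k h$, then $A\ge(1-\k)+(1+\k+2\k^2)h>2\k$, and the left side is nonpositive. Hence $G>0$.

{\em Step 2. The bounds $w>0$, $\theta<1/\kappa$, $G>0$ hold on the rest of the ray.} They hold just after the sonic point by Step 1 and Lemma~\ref{L:TRANS}. While they hold, $Y>2\k$ by \eqref{GY}. Consider a first point where one of them fails. There $\Gamma>0$ by \eqref{SIGNS}, and $w\ge\frac37$ by Lemma~\ref{L:MONO}. So $G=0$ or $\theta=1/\kappa$. In both cases $Y=2\k$ by \eqref{GY}, and $\hD Y>0$ by \eqref{MY}. This contradicts $Y>2\k$ before that point.

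By Lemma~\ref{L:MONO} we conclude that on the rest of the ray
\begin{equation}\label{REST}
\tfrac37\le w<1,\qquad \hD w\ge c>0,\qquad \mathcal R\ge\mathcal R_*>1 .
\end{equation}

{\em Step 3. $\theta$ stays away from $-1$.} It suffices to show that $\hD\theta>0$ whenever $\theta$ is close enough to $-1$. Fix $w_1<1$ with $(1+\k+2\k^2)w_1>1-\k$. For $w\ge w_1$ the claim follows from \eqref{MT} and $G>0$. For $w\le w_1$ we insert in \eqref{MT} the bound
\[
(1-\k\theta^2)G\ge\frac{K\mathcal R_*(1-w)^2}{1+w\theta}-2\k(1-\k w\theta),
\]
which follows from \eqref{GY}. The resulting lower bound for $K\hD\theta$ is continuous in $(\theta,w)$. At $\theta=-1$ it equals $K(\mathcal R_*-1)(1-w)>0$. This proves the claim.

By \eqref{RAY}, \eqref{REST} and Step 3, along the ray
\[
\frac{d\log r}{dw}=\frac{1-w}{(1+\theta)\hD w}\le C .
\]
Since $w<1$, the radius $r$ is bounded on the ray. This contradicts Definition~\ref{D:PROFILE}.
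\end{proof}

\section{The growing mode}\label{S:MODE}

In this section $0<\k<1$, and the naked profile has $U>0$ somewhere in the subsonic region. We work in that region and set
\[
M=\frac V\kappa,\qquad j=1-M^2,\qquad \pa_z=\frac j{1+h}D,\qquad \Lambda=1-\lambda,\qquad \Lambda_0=\frac{2\k}K .
\]
By Lemma~\ref{L:TRANS}, $z\to\infty$ at the sonic point and $j$ decays exponentially in $z$.

\subsection{Reduction to a Sturm-Liouville equation}

We linearise \eqref{FIRST} at fixed $(\tau,N)$. Where $U\ne0$, write the variations as
\begin{gather*}
\delta r=\Phi r_\tau,\qquad \delta m=\Phi m_\tau+\Psi,\qquad \delta\log n=\Phi\,\pa_\tau\log n+\tilde n,\\
\delta U=\Phi U_\tau+\tilde U,\qquad \delta\Gamma=\Phi\Gamma_\tau+\tilde\Gamma .
\end{gather*}
The five equations become
\begin{gather*}
\tilde U-\k U\tilde n=n^{-\k}U\dot\Phi,\qquad \tilde\Gamma-\Gamma\tilde n=n^{-\k}U\Phi',\\
\dot\Psi=-\k KPU\tilde n,\qquad \Psi'=KP\tilde\Gamma,\qquad \Gamma\tilde\Gamma-U\tilde U=-\Psi/r .
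\end{gather*}
The last three determine $\tilde n,\tilde\Gamma,\tilde U$. The first two then read
\begin{equation}\label{PHIPSI}
KPU^2n^{-\k}\Phi'=U\Psi'+\Gamma\dot\Psi/\k,\qquad KPU^2n^{-\k}\dot\Phi=U\dot\Psi+\Gamma\Psi'+KP\Psi/r .
\end{equation}
A mode growing like $L^{-\lambda}$ relative to the profile has $X\Psi=\Lambda\Psi$ and $X\Phi=(\Lambda-\Lambda_0)\Phi$. We restrict it to one slice and put $\mathfrak a=KP\Gamma n^{-\k}Vw^2$. By \eqref{DOT}, the system \eqref{PHIPSI} is
\begin{align}
\mathfrak a\,D\Phi&=M^2\big[(1-\k h)D\Psi-\Lambda(1+h)\Psi\big],\label{M1}\\
\mathfrak a\,D\Phi-(\Lambda-\Lambda_0)(1+h)\mathfrak a\Phi&=(1-V^2h)D\Psi+(1+h)\big(\Lambda V^2h+\Pi/K\big)\Psi.\label{M2}
\end{align}
The key unknown is
\[
Z=\Phi+V^2h\,\Psi/\mathfrak a .
\]
Subtract \eqref{M1} from \eqref{M2}, and use $\Lambda_0V^2h+\Pi/K=\Lambda_0-\k sj/K$, which is \eqref{PI}. This gives
\begin{equation}\label{M3}
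\pa_z\Psi=-\big(\Lambda M^2+\Lambda_0-\k sj/K\big)\Psi-(\Lambda-\Lambda_0)\mathfrak aZ .
\end{equation}
Next, $V^2h/\mathfrak a=-n^\k/(KPU)$ has logarithmic $D$-derivative $-s(1+h)/(Kh)$, by \eqref{DU}. So \eqref{M1} is equivalent to $\mathfrak a\,DZ=M^2[D\Psi-(1+h)(\Lambda+\k s/K)\Psi]$. With \eqref{M3} this becomes
\begin{equation}\label{M4}
\pa_zZ=-(\Lambda-\Lambda_0)M^2Z-(\Lambda+\Lambda_0)M^2\Psi/\mathfrak a .
\end{equation}
Define, integrating from the centre,
\[
I=\int M^2\,dz,\qquad I_1=\int\big(\Lambda_0-\k sj/K\big)\,dz,\qquad \mathfrak p=KP\Gamma n^{-\k}V\,e^{\Lambda_0I+I_1}>0 .
\]
Both integrands are $O(r^2)$ at the centre. At the sonic point $I-z$, $I_1-\Lambda_0z$ and $e^{-2\Lambda_0z}\mathfrak p$ are smooth functions of $r$. For $\Lambda\ne-\Lambda_0$ put
\begin{equation}\label{RECON}
Z=e^{-(\Lambda-\Lambda_0)I}\,\frac\chi w,\qquad \Psi=-\frac{e^{-\Lambda I-I_1}\,\mathfrak p}{(\Lambda+\Lambda_0)M^2}\,(w\pa_z\chi-\chi\pa_zw).
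\end{equation}
Then \eqref{M4} holds identically, and \eqref{M3} is equivalent to
\begin{equation}\label{SL}
\mathcal A\chi:=-\frac1{\mathfrak p}\pa_z\Big(\frac{\mathfrak p}{M^2}\pa_z\chi\Big)+\mathcal V\chi=-(\Lambda^2-\Lambda_0^2)\chi,\qquad \mathcal V=\frac1{\mathfrak pw}\pa_z\Big(\frac{\mathfrak p}{M^2}\pa_zw\Big).
\end{equation}
By construction $\mathcal Aw=0$.

\begin{lemma}[The potential is regular]\label{L:POT}
$\mathcal V$ equals $jM^{-2}(1+h)^{-2}$ times a polynomial in $(M^2,h,s)$.
\end{lemma}

\begin{proof}
By \eqref{DH}, $K\mathfrak pM^{-2}\pa_zw=Ff$, where
\[
F=\frac{\mathfrak pjV}{M^2(1+h)},\qquad f=s-2\k h+\k h^2(2-s).
\]
Hence $\mathcal V=jM^{-2}(1+h)^{-2}\,(jDf+f\,jD\log F)/(Kh)$. By Lemma~\ref{L:ODE} the expression $jDf+f\,jD\log F$ is a polynomial in $(M^2,h,s)$. We must show that it vanishes at $h=0$. There $f=s$ and
\begin{align*}
KjDf&=-\k js(4-s)+2M^2s\big(1-3\k-(1-\k)s\big),\\
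KjD\log F&=\k j(2-s)+2\k(1+M^2)-2M^2(1-\k)(1-s).
\end{align*}
The first line plus $s$ times the second is $-2\k js+2\k s(1-M^2)=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:MODE}}

By Proposition~\ref{P:OUT} the standing assumption of this section holds. Consider the Friedrichs realisation of $\mathcal A$ in $L^2(\mathfrak p\,dz)$.

Near the centre, $\mathcal A$ acts on $\chi/w$ as $-(r^4p_1)^{-1}\pa_r(r^4p_2\,\pa_r)$, with $p_1,p_2$ smooth, even and positive. This is a radial Laplacian in five dimensions. It contributes no essential spectrum, and locally square-integrable solutions $\chi/w$ of \eqref{SL} are smooth and even. Near the sonic point, by Lemma~\ref{L:POT},
\begin{equation}\label{AEND}
\mathcal A=-(1+O(j))\pa_z^2-(2\Lambda_0+O(j))\pa_z+O(j).
\end{equation}
So $\mathcal A$ is bounded below and its essential spectrum is $[\Lambda_0^2,\infty)$.

Let $z_0$ be the first zero of $w$. The function equal to $w$ for $z<z_0$ and to $0$ for $z>z_0$ lies in the form domain, and the quadratic form of $\mathcal A$ vanishes on it. It has a corner at $z_0$, so it is not an eigenfunction. Hence $\mathcal A$ has a negative eigenvalue. We write it as $-(\Lambda^2-\Lambda_0^2)$ with $\Lambda<-\Lambda_0$, and let $\chi$ be an eigenfunction. Then
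\[
\lambda=1-\Lambda>1+\Lambda_0=\frac{1+3\k}{1+\k}.
\]

It remains to check that the mode is smooth. In the variable $r$, the sonic point is a regular singular point of \eqref{SL}. By \eqref{AEND} the two behaviours there are $e^{(-\Lambda_0\pm\Lambda)z}$. The eigenfunction is the recessive solution, so it is $e^{(\Lambda-\Lambda_0)z}$ times a smooth function of $r$. By \eqref{RECON}, $wZ$ and $\Psi$ are therefore smooth up to the sonic point and across the zeros of $w$. At the centre $Z$ and $\Psi/r^5$ are smooth and even. Consequently
\[
\delta r=-\Gamma n^{-\k}wZ+\frac{\Psi}{KP},\qquad \delta m=\Psi-\k P\,\delta r
\]
are smooth, and $\delta r/r$ and $\delta m/r^3$ are smooth and even at the centre. Linearise the identity $(nr^2r_N)^2-(n^\k r_\tau)^2=1-2m/r$. The coefficient of $\delta\log n$ is $2(\Gamma^2-\k U^2)>0$, so $\delta\log n$ is smooth too, and then so are $\delta U$ and $\delta\Gamma$. The linearisations of \eqref{FIRST} and \eqref{EVOL} hold where $U\ne0$, and so everywhere by continuity. The mode is nonzero because $\chi$ is. \qed

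\section{Nonlinear analysis}\label{S:NONLIN}

In this section $\k\ge\frac19$, and we fix a naked profile with a mode as in Theorem~\ref{T:MODE}. Put $\lambda_0=1+\Lambda_0$, so that $1<\lambda_0<\lambda$. By Lemma~\ref{L:TRANS} we may fix $y_*<y_1<y_2$ with $\kappa<V<1$ on $(y_*,y_2]$.

\subsection{The equation for differences}

In the variables \eqref{SIM}, write $n$, $r$, $m$ for the rescaled quantities $e^\ell$, $r/L$, $m/L$. Then
\begin{align}
\pa_\sigma\ell+\mu y\ell_y+\tfrac2K&=-n^{-\k}\big(U_y/r_y+2U/r\big),\label{N1}\\
\pa_\sigma U+\mu yU_y&=-n^{-\k}\big(\k\Gamma^2\ell_y/r_y+m/r^2+\k n^Kr\big),\label{N2}\\
r^3/y^3=\mathsf H(\Gamma/n),&\qquad 3m/y^3=\mathsf H(n^\k\Gamma),\qquad \mathsf Hf(y):=3y^{-3}\int_0^yf(x)x^2dx.\label{N3}
\end{align}
The characteristic speeds are $c_\pm=\mu y\pm\kappa C$, where $C=n^{-\k}\Gamma/r_y$. For the profile $V=\mu y/C$. So $c_-$ vanishes on $[0,y_2]$ only at $y_*$, and $c_\pm(y_1)>0$.

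Let $\Hs=L^2([0,y_1],y^2dy)^2$. The operator $\mathsf H$ is bounded on $C^1$, and on $L^2(y^2dy)$ by Hardy's inequality, and $y\mathsf H$ is compact on $L^2(y^2dy)$. Since $\Gamma$ depends on $r/y$ and $m/y^3$ only through $m/r=O(y^2)$, \eqref{N3} is a Volterra system. Near the profile it determines $r/y$, $m/y^3$ and $\Gamma$ as smooth functions of $(\ell,U)\in C^1$. Their differences are bounded in $L^2(y^2dy)$ by the difference of $(\ell,U)$.

Let $f=(\nu,v)$ be the difference of $(\ell,U)$ for two solutions. We take $C$ and $\Gamma$ from the first solution, and obtain
\begin{equation}\label{DIFF}
\begin{aligned}
\pa_\sigma\nu+\mu y\nu_y+(C/\Gamma)(v_y+2v/y)&=(\mathcal Bf)_1+\mathsf e_1,\\
\pa_\sigma v+\mu yv_y+\k C\Gamma\,\nu_y&=(\mathcal Bf)_2+\mathsf e_2.
\end{aligned}
\end{equation}
Here $\mathcal B$ is the zeroth-order part of the linearisation at the profile, a bounded operator on $\Hs$. We call a solution of \eqref{DIFF} an \emph{$\eta$-solution} if $C$ and $\Gamma$ are within $\eta$ of their profile values in $C^1[0,y_1]$, $|\pa_\sigma\Gamma|\le\eta$, and $\|\mathsf e\|_\Hs\le\eta\|f\|_\Hs$. If both solutions are within $\eta$ of the profile in $C^1[0,y_1]$, then $f$ is an $O(\eta)$-solution. The bound for $\pa_\sigma\Gamma$ comes from \eqref{EVOL}.

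For $\eta=0$, \eqref{DIFF} is a bounded perturbation of a symmetric hyperbolic system on a ball in $\mathbb R^3$ with outflow boundary. Its weak solutions are unique, and it defines a semigroup $T(\sigma)$ on $\Hs$ which preserves $H^1$.

The nonlocal terms of $\mathcal B$ have coefficients that vanish at $y=0$. The only term where this is not evident is $\delta r/r$ in \eqref{N1}, and its coefficient is proportional to $U_y/r_y-U/r$. So $\mathcal B$ is a continuous matrix $\mathcal B_0(y)$ plus a compact operator. At the centre $n^{-\k}U_y/r_y=-\frac2{3K}$, which gives
\begin{equation}\label{CENTRE}
\mathcal B_0(0)=\operatorname{diag}\Big(\frac{2(1-3\k)}{3K},\,0\Big).
\end{equation}
The variables $f_\pm=v\pm\kappa\Gamma\nu$ satisfy
\begin{equation}\label{CHAR}
\pa_\sigma f_\pm+c_\pm\pa_yf_\pm\pm\kappa C\,\frac{f_++f_-}y=\text{bounded zeroth-order terms}.
\end{equation}

\begin{lemma}[Growth rate on the sound cone]\label{L:HOR}
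For the profile, write the $f_-$ equation near $y_*$ as $\pa_\sigma f_-+c_-\pa_yf_-=d(y)f_-+\tilde d(y)f_++\text{(compact)}$. Then at $y_*$
\[
\pa_yc_-=\frac A{K(1+h)}>0,\qquad d=1-\pa_yc_- .
\]
\end{lemma}

\begin{proof}
We have $c_-=\mu y(1-\kappa/V)$ and $D\log y=\mu(1+h)$. The first formula then follows from \eqref{DV}. For the second, let $\mathcal D=u-\kappa e$. By \eqref{EVOL},
\[
\mathcal DU-\kappa\Gamma\,\mathcal D\log n=\mathcal S:=-m/r^2-\k\rho r+2\kappa\Gamma U/r .
\]
On the sound cone $\alpha r\mathcal D=-X=\pa_\sigma$, with $1/\alpha=\kappa\Gamma(1+h)$. So $\mathcal DU=\mathcal D\Gamma=0$ there. To find $d$ we linearise, omitting $\delta r$, $\delta m$ and $f_+$. Thus $v=f_-/2$, $\nu=-f_-/(2\kappa\Gamma)$, $\delta\Gamma=-\kappa hv$ and $\delta\mathcal D=\nu(\mathcal D-(1-\k)u)$. We get
\[
r\mathcal Df_-=\nu r\big[(1-\k)(\dot U-\kappa\Gamma\dot n/n)-\mathcal S\big]+\kappa\,\delta\Gamma\,r\mathcal D\log n-\k KP\nu+2\kappa(\Gamma v+U\delta\Gamma).
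\]
By Section~\ref{S:ODE}, the background values at the sonic point are
\begin{gather*}
r\mathcal D\log n=\frac{2\kappa\Gamma(1+h)}K,\qquad r\mathcal S=-\frac{2\k\Gamma^2(1+h)}K,\\
r\Big(\dot U-\kappa\Gamma\frac{\dot n}n\Big)=-\frac{2\k\Gamma^2(s+(1-\k)h)}K,\qquad KP=\frac{2\k\Gamma^2(1-\k h)(1+h)}K .
\end{gather*}
Substituting, $Kr\mathcal Df_-=\kappa\Gamma\big(2\k+(1-\k)s-2\k h\big)f_-=\kappa\Gamma\big(K(1+h)-A\big)f_-$. Multiplication by $\alpha/K$ gives the claim.
\end{proof}

\subsection{High frequencies and the invariant cone}

\begin{lemma}[High frequencies grow slowly]\label{L:HIGH}
There is a constant $C_0$ with the following property. Let $S>0$ and $\eta_i\to0$, and let $f_i$ be $\eta_i$-solutions on $[0,S]$ with $f_i(0)\rightharpoonup f^0$ weakly in $\Hs$. Then $f_i(S)\rightharpoonup T(S)f^0$ and
\begin{equation}\label{LY}
\limsup\|f_i(S)-T(S)f^0\|\le C_0e^{\lambda_0S}\limsup\|f_i(0)-f^0\| .
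\end{equation}
\end{lemma}

\begin{proof}
The basic energy estimate bounds $f_i$ in $L^\infty([0,S];\Hs)$. By the equation and uniqueness, $f_i(\sigma)\rightharpoonup T(\sigma)f^0$ for every $\sigma$. We shall prove
\begin{equation}\label{LY2}
\limsup\|f_i(S)\|\le C_0e^{\lambda_0S}\limsup\|f_i(0)\|+C_S\|f^0\|,
\end{equation}
using about the errors only that $\mathsf e_i\to0$ in $L^\infty([0,S];\Hs)$. Applying \eqref{LY2} to $f_i-T(\sigma)f^1$ with $f^1$ smooth, and letting $f^1\to f^0$, then gives \eqref{LY}.

{\em Step 1. Weights.} Consider $\mathcal E=\int_0^{y_1}(W_+f_+^2+W_-f_-^2)\,y^2dy$, where
\[
W_\pm=1\ \text{ on }[0,y_c],\qquad W_\pm=\exp\Big(-A_1\int_{y_c}^yc_\pm\Big)\ \text{ on }[y_c,y_1],
\]
with the speeds of the profile. Compute $d\mathcal E/d\sigma$ from \eqref{CHAR}. The boundary term at $y_1$ is nonpositive. Apart from compact terms and terms that tend to zero with $i$, the integrand is a quadratic form in $(f_+,f_-)$.

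On $[0,y_c]$ the terms with $1/y$ cancel against the derivative of $y^2$. By \eqref{CENTRE}, the eigenvalues of the form at $y=0$ are
\[
3\mu=\frac{1+3\k}K,\qquad 3\mu+\frac{4(1-3\k)}{3K}=\frac{7-3\k}{3K}.
\]
Both are at most $2$, since $\k\ge\frac19$. We fix $y_c$ so small that the form is at most $2\lambda_0(f_+^2+f_-^2)$ on $[0,y_c]$.

On $[y_c,y_1]$ the coefficient of $W_\pm f_\pm^2$ is $q_\pm(y)-A_1c_\pm^2$, with $q_\pm$ continuous and independent of $A_1$. Here $c_+>0$, and $c_-$ vanishes only at $y_*$. By Lemma~\ref{L:HOR},
\[
q_-(y_*)=2d+\pa_yc_-=2-\pa_yc_-<2 .
\]
So for large $A_1$ both coefficients are at most $2\lambda_0$. With a bounded continuous function $b_1$ and a compact operator $\mathcal K$ we obtain
\begin{equation}\label{ENERGY}
\frac{d\mathcal E}{d\sigma}\le2\lambda_0\mathcal E+\int_{y_c}^{y_1}b_1f_+f_-\,dy+\langle\mathcal Kf,f\rangle+o(1).
\end{equation}

{\em Step 2. The remaining terms are weakly continuous.} This is clear for $\langle\mathcal Kf_i,f_i\rangle$. Away from the centre, $\pa_\sigma f_{i\pm}+\pa_y(c_\pm f_{i\pm})$ is bounded in $L^2$. The speeds converge uniformly and $c_+-c_-\ge c>0$. By the div-curl lemma \cite{Mu}, $f_{i+}f_{i-}$ converges to the product of the weak limits, in distributions on $(0,S)\times(y_c,y_1)$.

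Nothing concentrates on the boundary of this rectangle. At $\sigma=0$ and $\sigma=S$ this follows from the bound in $L^\infty_\sigma L^2_y$. Near $y=y_c$ and $y=y_1$ the speeds do not vanish, so \eqref{CHAR} bounds $f_{i\pm}$ in $L^\infty_yL^2_\sigma$.

Multiply \eqref{ENERGY} by $e^{-2\lambda_0\sigma}$ and integrate. The two extra terms converge to their values on $T(\sigma)f^0$, which are at most $C_S\|f^0\|^2$. Since $\mathcal E$ is equivalent to $\|f\|^2$, this proves \eqref{LY2}.
\end{proof}

Take $\eta_i=0$ and $f^0=0$. The lemma shows that $T(S)$ is within $C_0e^{\lambda_0S}$ of the compact operators, for every $S$. So the essential spectral radius of $T(1)$ is at most $e^{\lambda_0}$ \cite{Nu}.

On the other hand, the restriction of $T(\sigma)f$ to $[0,y_*]$ depends only on that of $f$. Indeed $c_\pm(y_*)\ge0$, and \eqref{N3} integrates outward. Extend the mode of Theorem~\ref{T:MODE} arbitrarily to $[0,y_1]$. Its component $(\nu,v)$ is nonzero by \eqref{N3}, so the spectral radius of $T(1)$ is at least $e^\lambda$.

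Hence there are numbers $\lambda_0<\lambda_1<\lambda_2$ and complementary spectral projections $P_u,P_s$, with $P_u\neq0$ of finite rank, such that for integers $S\ge0$
\[
\|T(S)P_sf\|\le C_1e^{\lambda_1S}\|P_sf\|,\qquad \|T(S)P_uf\|\ge C_1^{-1}e^{\lambda_2S}\|P_uf\| .
\]
We define the nonempty open cone $\mathcal C=\{f\in\Hs:\ \|P_sf\|<\|P_uf\|\}$.

\begin{lemma}[Invariant cone]\label{L:CONE}
There are $S$ and $\eta_0>0$ such that every $\eta_0$-solution on $[0,S]$ with $f(0)\in\mathcal C$ satisfies $f(S)\in\mathcal C$ and $\|P_uf(S)\|\ge2\|P_uf(0)\|$.
\end{lemma}

\begin{proof}
Fix an integer $S$, and suppose that there are counterexamples $f_i$ with $\eta_i\to0$. Normalise $\|P_uf_i(0)\|=1$ and pass to a weak limit $f^0$. Then $\|P_uf^0\|=1$ and $\|P_sf^0\|\le1$. By Lemma~\ref{L:HIGH},
\[
\lim\|P_uf_i(S)\|\ge C_1^{-1}e^{\lambda_2S},\qquad \limsup\|P_sf_i(S)\|\le C_2e^{\lambda_1S},
\]
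with $C_2$ independent of $S$. For large $S$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{T:MAIN}}

We call a radial solution \emph{$\eta$-close from $\tau=0$ on} if there is $\tau_*>0$ such that it is defined on $\{0\le\tau<\tau_*,\ y\le y_2\}$, and $(\ell,U)$ is within $\eta$ of $(\bar\ell,\bar U)$ in $C^1[0,y_2]$ at all these times. Two such solutions may have different $\tau_*$, and the next lemma deals with this.

\begin{lemma}[Separation]\label{L:SEP}
For small $\eta$ the following holds. Let two solutions be $\eta$-close from $\tau=0$ on, and let their central values of $\log n$ at $\tau=0$ differ by at most $\eta$. Then their difference at $\tau=0$, in the similarity variables of the first, is not in $\mathcal C$.
\end{lemma}

\begin{proof}
Let $L_1,L_2$ be the two length scales and $b=\log(L_2/L_1)$. By \eqref{SIM}, $e^{\lambda_gb}-1$ is a constant multiple of $e^{\lambda_g\sigma}$. In the variables of the first solution, and while $b$ is small, the second is within $O(\eta)$ of
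\[
\big(\bar\ell(e^{-\mu b}y)-2b/K,\ \bar U(e^{-\mu b}y)\big)=(\bar\ell,\bar U)+b\,\mathsf g+O(b^2)\qquad\text{in }C^1[0,y_1].
\]
The left side is a time translate of the profile, so $T(\sigma)\mathsf g=e^{\lambda_g\sigma}\mathsf g$. Since $\lambda_g<\lambda_1$, we have $P_u\mathsf g=0$. Also $\mathsf g\ne0$. Let $f$ be the second solution minus the first. While $b$ is small, $f$ is an $O(\eta+|b|)$-solution and
\[
f=b\,\mathsf g+O(\eta+b^2)\quad\text{in }\Hs .
\]
If $f\in\mathcal C$ at such a time, then $\|f\|\le2\|P_uf\|\le C(\eta+b^2)$. So $|b|\le C(\eta+b^2)$, and therefore $|b|+\|f\|\le C_3\eta$.

Initially $b=O(\eta)$, by the assumption on the central densities. Suppose that $f\in\mathcal C$ initially. Then $b=O(\eta e^{\lambda_gS})$ for the next $S$ units of $\sigma$, so Lemma~\ref{L:CONE} applies if $\eta$ is small. After this time $f$ is again in $\mathcal C$, and $|b|+\|f\|\le C_3\eta$ again. By induction $\|f\|\le C_3\eta$ at all steps while $\|P_uf\|$ doubles at each. This is impossible.
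\end{proof}

Fix such an $\eta$. For $t_0>0$, let $\mathcal F\subset\X_{\rm rad}$ be the set of data whose development is $\eta$-close from $\tau=0$ on. Here $\tau=0$ is the comoving slice through the central point at proper time $t_0$ from the initial slice $\Sigma$.

\begin{lemma}\label{L:ND}
The set $\mathcal F$ is nowhere dense.
\end{lemma}

\begin{proof}
Let $d\in\mathcal F$, and let $\mathbb B=\{\tau=0,\ y\le y_2\}$ in its development. Choose $f^1\in\mathcal C$ smooth on $[0,y_2]$, with even and odd components. Replace $(\ell,U)$ on $\mathbb B$ by $(\ell,U)+\delta f^1$ and solve \eqref{N3}. This gives smooth radial data on $\mathbb B$ with the fluid at rest relative to the slice. Interpolate their metric and second fundamental form with the original ones, by a cutoff equal to $1$ for $y\le y_1$ and to $0$ near $y=y_2$. For small $\delta$ the condition $\mathsf E>|\mathsf J|$ persists, so the result is again a datum for \eqref{EE}.

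Extend $\mathbb B$ to a radial Cauchy surface (see \cite{BS}; here this is a construction in the two-dimensional quotient). Solve backward in time in the wave map gauge relative to $g$. The set $J^-(\mathbb B)\cap J^+(\Sigma)$ is compact. By Cauchy stability and finite speed of propagation, the perturbed solution reaches $\Sigma$ for small $\delta$. It induces data $d_\delta\in\X_{\rm rad}$ which agree with $d$ outside a fixed compact set and tend to $d$ in $C^\infty$. After a small compactly supported deformation of $\Sigma$, the perturbed slice lies at central proper time exactly $t_0$.

At $\tau=0$ the difference between the solutions with data $d_\delta$ and $d$ is $\delta f^1\in\mathcal C$. Since $\mathcal C$ is open, Cauchy stability shows that the difference lies in $\mathcal C$ for all data in a neighbourhood of $d_\delta$. For small $\delta$, Lemma~\ref{L:SEP} shows that this neighbourhood misses $\mathcal F$. So every open set that meets $\mathcal F$ contains a nonempty open set that does not.
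\end{proof}

To finish, fix rationals $y_1<y_2$, and consider all naked profiles for which they are admissible choices. By Theorem~\ref{T:MODE} each has a growing mode, and hence its own constant $\eta$ from Lemma~\ref{L:SEP}. Their restrictions form a subset of the separable space $C^1[0,y_2]$. So countably many of the balls of radius $\eta/2$ about them cover this subset. A datum as in Definition~\ref{D:FORM} therefore lies in one of the sets $\mathcal F$, for some rational $y_1,y_2,t_0$ and one of these countably many profiles. Lemma~\ref{L:ND} completes the proof. \qed

\section{Rotation: proof of Theorem~\ref{T:ROT}}\label{S:ROT}

No symmetry is assumed in this section. On $u^\perp$ write $\nabla u=\Theta+\omega$, with $\Theta$ symmetric and $\omega$ antisymmetric, and use operator norms. Put
\[
\lambda_r=\frac{1-9\k}{3(1+\k)}>0 .
\]

\begin{lemma}[Vorticity leaves the self-similar regime]\label{L:VORT}
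If $\omega\ne0$ at one point of a flow line, then $\omega\neq0$ along it. If moreover $\big|(T-t)\nabla u+\frac2{3K}\mathrm{Id}\big|\le\eta<\lambda_r/4$ for $t\in[t_1,t_2]$, then
\[
\Big(\frac{T-t_2}{T-t_1}\Big)^{\lambda_r-4\eta}\ge\frac{(T-t_1)\,|\omega(t_1)|}\eta .
\]
In particular, the flow line does not end in an isotropic self-similar singularity.
\end{lemma}

\begin{proof}
The Euler equations say that $\varpi=d(n^\k u^\flat)$ satisfies $\iota_u\varpi=0$, and that $\dot n/n=-\operatorname{tr}\Theta$. Since $\varpi$ is closed, $\mathcal L_u\varpi=0$, which gives the first claim. On $u^\perp$ the form $\varpi$ is a constant multiple of $n^\k\omega$. If $\mathbf e$ is the unit vector along the axis of $\omega$, then $\mathcal L_u\varpi=0$ yields
\[
\frac d{dt}\log|\omega|=-(1-\k)\operatorname{tr}\Theta+\Theta(\mathbf e,\mathbf e)\ge\frac1{T-t}\Big(\frac{4-6\k}{3K}-4\eta\Big)=\frac{1+\lambda_r-4\eta}{T-t}.
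\]
Integrate, and use $(T-t_2)|\omega(t_2)|\le\eta$.
\end{proof}

It remains to create vorticity on all of $\Omega$, which we may take to be centred at the origin. Write $\bar g=dl^2+r(l)^2\gamma_{\mathbb S^2}$, and put
\[
\psi=\frac{x^1dx^2-x^2dx^1}{|x|^2},\qquad k_1=f(l)\,(dl\otimes\psi+\psi\otimes dl).
\]
Then $k_1$ is trace-free and orthogonal to $k$, and $\operatorname{div}k_1=r^{-2}\pa_l(r^2f)\,\psi$. So replacing $k$ by $k+\delta k_1$ changes $\mathsf E$ and $|\mathsf J|^2$ by $O(\delta^2)$. It changes $\mathsf J^\flat$ by $c\,\delta\,r^{-2}\pa_l(r^2f)\psi$, with a fixed constant $c\ne0$.

The pull-back of $n^\k u^\flat$ to the initial slice is $F(\mathsf E,|\mathsf J|^2)\,\mathsf J^\flat$, with $F$ smooth and nowhere zero. Evaluate $F$ on the radial datum, and let $f$ be the solution of
\[
cF\,r^{-2}\pa_l(r^2f)=|x|^2,\qquad f(0)=0,
\]
cut off outside a neighbourhood of $\Omega$. Then $f/|x|^3$ is smooth and even, so $k_1$ is smooth. For small $\delta$ the pair $(\bar g,k+\delta k_1)$ lies in $\X$. Radial one-forms are closed, so on $\Omega$ the pull-back of $\varpi$ is
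\[
2\delta\,dx^1\wedge dx^2+O(\delta^2).
\]
For small $\delta\ne0$ this vanishes nowhere on $\Omega$, and the same is true for all nearby data. Lemma~\ref{L:VORT} now applies to every flow line starting in $\Omega$. \qed

\begin{thebibliography}{99}
\small
\bibitem{BS} A. N. Bernal, M. S\'anchez, Further results on the smoothability of Cauchy hypersurfaces and Cauchy time functions, Lett. Math. Phys. 77 (2006).
\bibitem{Bi} P. Bizo\'n, Equivariant self-similar wave maps from Minkowski spacetime into 3-sphere, Comm. Math. Phys. 215 (2000).
\bibitem{CG} B. J. Carr, C. Gundlach, Spacetime structure of self-similar spherically symmetric perfect fluid solutions, Phys. Rev. D 67 (2003).
\bibitem{CB} Y. Choquet-Bruhat, General Relativity and the Einstein Equations, Oxford University Press, 2009.
\bibitem{Ch94} D. Christodoulou, Examples of naked singularity formation in the gravitational collapse of a scalar field, Ann. of Math. 140 (1994).
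\bibitem{Ch99a} D. Christodoulou, On the global initial value problem and the issue of singularities, Class. Quantum Grav. 16 (1999).
\bibitem{Ch99b} D. Christodoulou, The instability of naked singularities in the gravitational collapse of a scalar field, Ann. of Math. 149 (1999).
\bibitem{CRS} S. Cicortas, I. Rodnianski, E. Sandine, Instability of self-similar implosions for the compressible Euler equations, arXiv:2611.07762.
\bibitem{EC} C. R. Evans, J. S. Coleman, Critical phenomena and self-similarity in the gravitational collapse of radiation fluid, Phys. Rev. Lett. 72 (1994).
\bibitem{FR} H. Friedrich, A. Rendall, The Cauchy problem for the Einstein equations, Lecture Notes in Physics 540, Springer, 2000.
\bibitem{Gu} C. Gundlach, Critical gravitational collapse of a perfect fluid: nonspherical perturbations, Phys. Rev. D 65 (2002), arXiv:gr-qc/9906124.
\bibitem{GHJ} Y. Guo, M. Had\v zi\'c, J. Jang, Naked singularities in the Einstein-Euler system, Ann. PDE 9 (2023).
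\bibitem{GHJS} Y. Guo, M. Had\v zi\'c, J. Jang, M. Schrecker, Nonlinear stability of the Larson-Penston collapse, arXiv:2509.12435.
\bibitem{HM} T. Harada, H. Maeda, Convergence to a self-similar solution in general relativistic gravitational collapse, Phys. Rev. D 63 (2001).
\bibitem{KL} G. Keller, C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa 28 (1999).
\bibitem{KHA} T. Koike, T. Hara, S. Adachi, Critical behavior in gravitational collapse of radiation fluid: a renormalization group (linear perturbation) analysis, Phys. Rev. Lett. 74 (1995).
\bibitem{LLZ} J. Li, T. Li, X.-P. Zhu, Instability of naked singularities of perfect fluid under $C^{1,\alpha}$ gravitational perturbations, arXiv:2609.23357.
\bibitem{LZ} J. Li, X.-P. Zhu, Scalar perturbations to naked singularities of perfect fluid, arXiv:2505.20766.
\bibitem{MS} C. W. Misner, D. H. Sharp, Relativistic equations for adiabatic, spherically symmetric gravitational collapse, Phys. Rev. 136 (1964).
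\bibitem{MT} E. Mitsuda, A. Tomimatsu, Stability analysis of self-similar behaviors in perfect fluid gravitational collapse, arXiv:gr-qc/0605064.
\bibitem{Mu} F. Murat, Compacit\'e par compensation, Ann. Scuola Norm. Sup. Pisa 5 (1978).
\bibitem{Nu} R. D. Nussbaum, The radius of the essential spectrum, Duke Math. J. 37 (1970).
\bibitem{OP} A. Ori, T. Piran, Naked singularities and other features of self-similar general-relativistic gravitational collapse, Phys. Rev. D 42 (1990).
\bibitem{Pe} R. Penrose, Gravitational collapse: the role of general relativity, Riv. Nuovo Cimento 1 (1969).
\bibitem{SZ} J. Singh, W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations II: linearized stability, arXiv:2605.16095.
\bibitem{Zh} W. Zheng, Nonlinear stability of continuously self-similar naked singularities for the Einstein-scalar field equations I: main results, arXiv:2605.16235.
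\end{thebibliography}

\end{document}
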